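\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\Tr}{Tr}
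\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Motivic Hodge numbers of special fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a discrete valuation ring of mixed characteristic $(0,p)$. We construct
additive invariants on the Grothendieck ring of varieties over its fraction field which
send the generic fibre of a smooth projective $R$-scheme to the Hodge and de Rham
polynomials of its \emph{special} fibre. We also show that the class of the generic fibre in
the completed Grothendieck ring determines the integral Hodge and de Rham cohomology of
the model, including torsion. In particular, Calabi--Yau varieties in characteristic $p$
with birational liftings have the same Hodge numbers, in every dimension and for every $p$.
This settles the liftable case of a question of de Fernex and Mere. No resolution of
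singularities in positive or mixed characteristic is used.
\end{abstract}

\maketitle

\section{Introduction}

Over a field $C$ of characteristic zero, the Hodge polynomial of smooth projective
varieties extends additively to the Grothendieck ring $K_0(\Var_C)$. Put $\bL=[\bA^1]$.
Let $\widehat\cM_C$ be the completion of $K_0(\Var_C)[\bL^{-1}]$ with respect to the
subgroups spanned by the classes $[Y]\bL^{-i}$ with $\dim Y-i\le -m$. Two smooth
projective varieties are \emph{$K$-equivalent} if their canonical divisors have the same
pullback to a common resolution. For example, birational varieties with nef canonical
class are $K$-equivalent \cite{Ko}. By Kontsevich's theorem, $K$-equivalent varieties have
the same class in $\widehat\cM_C$ (see \cite{DL}). Hence they have the same Hodge numbers,
which refines Batyrev's theorem on Betti numbers \cite{Bat}.

In characteristic $p$ this argument stops for want of an additive extension of the Hodge
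numbers $h^{j,q}(X)=\dim H^q(X,\Omega^j_X)$. De Fernex and Mere asked whether
$K$-equivalent varieties in characteristic $p$, for instance birational Calabi--Yau
varieties, nevertheless have the same Hodge numbers (see \cite[\S1]{ASS}). The closest
earlier results are the following.
\begin{itemize}
\item Annala, Satriano and Sundbo \cite{ASS} construct the additive extension, and answer
the question, \emph{assuming} resolution of singularities in characteristic $p$.
\item Without that assumption they prove the equality for birational Calabi--Yau
varieties of dimension at most four \cite[Appendix]{ASS}.
\item For a variety which lifts to characteristic zero, integral $p$-adic Hodge theory
bounds its de Rham Betti numbers from below by the mod $p$ Betti numbers of the generic
fibre. The inequality can be strict \cite[\S\S1--2]{BMS}.
\end{itemize}

So the question remains even when everything lifts. One can then apply weak factorization
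to the generic fibres, but the intermediate varieties and the centres may have arbitrarily
bad reduction. The blow-up formula for relative differential forms \cite{Gros} needs
centres which are smooth over the base, and does not apply to them.

Let $R$ be a discrete valuation ring of characteristic zero with residue field $k$ of
characteristic $p>0$. Let $C$ be a completed algebraic closure of the fraction field of
$\widehat R$.

\begin{prob}\label{problem}
Let $\cX$ be smooth and projective over $R$. Does the class of $\cX_C$ in $K_0(\Var_C)$,
or even in $\widehat\cM_C$, determine the Hodge numbers of $\cX_k$?
\end{prob}

We show that it does.

\begin{thm}\label{thm:A}
There are group homomorphisms
$$\Phi:K_0(\Var_C)\to\bZ[u,v],\qquad \Psi:K_0(\Var_C)\to\bZ[t]$$
with the following properties.
\begin{enumerate}
\item[(i)] For every smooth projective $R$-scheme $\cX$,
$$\Phi([\cX_C])=\sum_{j,q}h^{j,q}(\cX_k)\,u^jv^q,\qquad
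\Psi([\cX_C])=\sum_i\dim_kH^i_{\dR}(\cX_k)\,t^i .$$
\item[(ii)] $\Phi(\bL\xi)=uv\,\Phi(\xi)$ and $\Psi(\bL\xi)=t^2\,\Psi(\xi)$.
\item[(iii)] For every variety $Y$, the polynomials $\Phi([Y])$ and $\Psi([Y])$ have total
degree at most $2\dim Y$.
\end{enumerate}
\end{thm}

The same construction sees all of the torsion.

\begin{thm}\label{thm:B}
Let $\cX,\cX'$ be smooth projective $R$-schemes with $[\cX_C]=[\cX'_C]$ in
$\widehat\cM_C$, for example with $K$-equivalent generic fibres. Then there are
isomorphisms of $R$-modules
$$H^q(\cX,\Omega^j_{\cX/R})\cong H^q(\cX',\Omega^j_{\cX'/R}),\qquad
H^i_{\dR}(\cX/R)\cong H^i_{\dR}(\cX'/R)$$
for all $j,q,i$. The special fibres have the same Hodge numbers and de Rham Betti numbers.
If $k$ is perfect and $R=W(k)$, their crystalline cohomology groups are isomorphic as
$W(k)$-modules.
\end{thm}

\begin{cor}\label{cor:C}
Let $X,X'$ be smooth projective geometrically connected $k$-varieties with nef canonical
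class, for example Calabi--Yau varieties. They have the same Hodge numbers and de Rham
Betti numbers in each of the following cases.
\begin{enumerate}
\item[(i)] They have smooth projective liftings to $R$ which are birational over $C$.
\item[(ii)] $X$ has a smooth projective lifting to $R$, $H^2(X,\cO_X)=0$, and $X,X'$ have
a common open subset whose complement has codimension at least three in both.
\end{enumerate}
\end{cor}

\begin{rem}
The invariant $\Phi$ cannot be recovered from Hodge theory in characteristic zero. For
$p=2$ there are liftable Enriques surfaces with $h^{0,1}=0$ and with $h^{0,1}=1$
\cite{BM,Lie}. Their generic fibres, viewed as complex surfaces, have isomorphic integral
Hodge structures. By Theorem~\ref{thm:B} their classes in $\widehat\cM_C$ differ.
\end{rem}

By Bittner's theorem \cite{Bit}, it suffices to attach numbers to \emph{all} smooth
projective $C$-varieties and to verify a blow-up relation. We take the cohomology of the
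sheaf of differential forms of norm $<1$ on the Berkovich space, reduced modulo an element
$\pi$. These sheaves are algebraic variants of the unit balls of Temkin's K\"ahler
seminorm \cite{Te}; forms on valuation rings also replace resolution of singularities in
\cite{HKK}. In \S3 we show that this cohomology recovers that of a smooth model, when there
is one.

For a variety with bad reduction we cannot exclude infinitely many elementary divisors.
In \S4 we prove that only finitely many exceed any given size, and in \S5 we count these.
The count loses nothing for a smooth model over $R$, because there each elementary divisor
is a power of the uniformizer. The finiteness is derived from a K\"unneth formula by the
classical argument with the class of the diagonal. The K\"unneth formula combines the
ramification theory of Gabber and Ramero \cite{GR} with a global-to-local induction
modelled on Deligne's in \cite{Del}.

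The following problems are not settled here.
\begin{enumerate}
\item We do not answer the question of de Fernex and Mere for varieties or birational maps
which do not lift, and we construct no invariant on $K_0(\Var_k)$.
\item Our $\Phi$ and $\Psi$ involve the choice of a threshold. We do not know whether their
values on a fixed variety with bad reduction stabilize as the threshold is lowered.
\item One would expect $\Phi$ to compute the logarithmic Hodge numbers of a semistable
special fibre. We do not prove this.
\end{enumerate}

\section{Berkovich spaces and Gabber--Ramero's ramification theory}

Let $O$ be the valuation ring of $C$ and $\fm$ its maximal ideal. It is a flat $O$-module
and $\fm^2=\fm$. Fix $0\ne\pi\in\fm$ and put $\Lambda=O/\pi$. A \emph{valued field} is a
field $K\supset C$, not necessarily complete, with a non-archimedean absolute value
extending that of $C$. We write $K^\circ$, $\widetilde K$ and $K^h$ for its valuation ring,
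residue field and henselization. Differential forms on $C$-schemes are always taken
relative to $C$.

Let $Y$ be a separated scheme of finite type over a valued field $K$. A point $y$ of
$Y^\an$ is a point $\rho(y)\in Y$ together with an absolute value on its residue field
extending that of $K$. We denote the resulting valued field by $\kappa(y)$. As a
topological space, $Y^\an$ is the Berkovich space of $Y_{\widehat K}$. The fibre of a map
$Y'^{\an}\to Y^\an$ over $y$ is $(Y'_{\kappa(y)})^\an$. We write $\bB^d_K$ for the closed
unit polydisc. We use the following facts; for the first two see
\cite[Chapters 2--4]{Ber}.
\begin{enumerate}
\item[(B1)] $Y^\an$ is locally compact and Hausdorff, and proper morphisms induce proper
maps. Compact subsets have cohomological dimension at most $\dim Y$. If $K=C$, the
$C$-points of a dense Zariski open subset are dense in $Y^\an$.
\item[(B2)] $\bB^1_K$ and $(\bA^1_K)^\an$ are contractible trees. A connected subset with
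more than one point contains a point $y$ of type 2, that is, one for which
$\widetilde{\kappa(y)}$ is transcendental over $\widetilde K$.
\item[(B3)] (Bartenwerfer, van der Put \cite{Bar,vdP}.) The sheaf of analytic functions of
absolute value $<1$ on the disc has vanishing $H^1$. Explicitly, let $f_i$ be analytic
functions on the members of a finite affinoid covering of $\bB^1_K$, with $|f_i-f_j|<1$ on
the overlaps. Then there is $f\in\widehat K\langle t\rangle$ with $|f-f_i|<1$ for all $i$.
\end{enumerate}
On compact Hausdorff spaces of finite cohomological dimension, sheaf cohomology commutes
with filtered colimits and satisfies proper base change and the projection formula. We use
this freely.

From \cite{GR} we need three results. ``Almost'' refers to the ideal $\fm$.
\begin{enumerate}
\item[(GR1)] $\Omega_{K^\circ/O}$ is torsion free for every valued field $K$
\cite[Theorem 6.5.20]{GR}.
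\item[(GR2)] Let $K$ be henselian and equal to its maximal tame extension, and let
$[L:K]=p$. Then $L^\circ$ is a filtered union of finite subalgebras $K^\circ[\alpha]$
\cite[Proposition 6.3.13]{GR}.
\item[(GR3)] Let $L/E$ be a finite extension of henselian valued fields. Then $L^\circ$ is
almost finitely generated and almost projective over $E^\circ$. The module
$\Omega_{L^\circ/E^\circ}$ is uniformly almost finitely generated. Its zeroth Fitting ideal
is almost equal to the different, that is, to the annihilator of the cokernel of the trace
form $L^\circ\to\operatorname{Hom}_{E^\circ}(L^\circ,E^\circ)$
\cite[Proposition 6.3.8, Theorem 6.3.23]{GR}.
\end{enumerate}

\begin{defn}
For a valued field $K$, let $A^j(K)\subset\Omega^j_K$ be the subgroup generated by the forms
$$g\,\dlog f_1\wedge\dots\wedge\dlog f_j,\qquad |g|<1,\quad f_i\in K^\times .$$
Put $F^j(K)=A^j(K)/\pi A^j(K)$.
\end{defn}

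Since $|C^\times|$ is dense, $A^j(K)$ is $\fm$ times the image of $\Omega^j_{K^\circ/O}$.
So if $L^\circ$ is a filtered colimit of \'etale $K^\circ$-algebras, then
\begin{equation}\label{eq:etale}
A^j(L)=A^j(K)\otimes_{K^\circ}L^\circ .
\end{equation}
In particular $F^j(K)=F^j(K^h)$.

\begin{lem}\label{lem:trace}
Let $L$ be a finite extension of a valued field $K$. Suppose that $\omega\in\Omega^j_L$ lies
in $A^j(L)$ for each extension of the absolute value to $L$. Then
$\Tr_{L/K}\omega\in A^j(K)$.
\end{lem}

\begin{proof}
We first check \eqref{eq:etale} for the maximal tame extension $K^t$ of $K^h$. It holds for
the strict henselization. Beyond that, $K^t$ is built from extensions $E(\alpha)/E$ of prime
degree $\ell\ne p$, with $\alpha^\ell\in E$ and $|\alpha|\notin|E^\times|$. For
$f=\sum_{i<\ell}a_i\alpha^i$ we have $|a_i\alpha^i|\le|f|$ and
$$\dlog f=\sum_{a_i\neq0}\frac{a_i\alpha^i}{f}\Bigl(\dlog a_i+\frac i\ell\dlog\alpha^\ell\Bigr).$$
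This gives \eqref{eq:etale} for each such step. By faithful flatness,
$A^j(K^t)\cap\Omega^j_K=A^j(K)$.

Traces commute with base change, so we may assume $K=K^t$. Its absolute Galois group is then
a pro-$p$ group, so $L/K$ is a tower of extensions of degree $p$, and we may assume
$[L:K]=p$. By (GR2) it is enough to show that $\Tr(b\,d\alpha)\in K^\circ dK^\circ$ for
$b\in K^\circ[\alpha]$, where $\alpha\in L^\circ\setminus K$. Let $f=\sum c_it^i$ be the
minimal polynomial of $\alpha$. Then $d\alpha=-\sum\alpha^i dc_i/f'(\alpha)$, and
$\Tr\bigl(K^\circ[\alpha]/f'(\alpha)\bigr)\subset K^\circ$ by Euler's formula.
\end{proof}

The next lemma says that a valued function field is as close to unramified as we wish over
a suitable rational subfield.

\begin{lem}\label{lem:proj}
Let $K$ be a valued field, finitely generated over $C$. Put $N=\trdeg K/C$ and
$r=\trdeg\widetilde K/\widetilde C$, and let $0\neq c\in\fm$. There is a transcendence basis
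$x_1,\dots,x_N\in K^\circ$ with the following properties.
\begin{enumerate}
\item The residues of $x_1,\dots,x_r$ are algebraically independent over $\widetilde C$.
\item For $E=C(x_1,\dots,x_N)^h$ and $L=K^h$ there are finitely many $b_i,b_i'\in L^\circ$
with $cz=\sum_ib_i\Tr_{L/E}(b_i'z)$ for all $z\in L$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $a\in\fm$ with $|a|>|p|$ and $|a|^N>|c|$. By (GR1), $M=\Omega_{K^\circ/O}$ is a
submodule of the $N$-dimensional space $\Omega^1_K$. Let $W$ be the separated completion of
$\Omega^1_K$ for the seminorm $\|\omega\|=\inf\{|b|:\omega\in bM\}$. It is a normed
$\widehat K$-space of dimension $s\le N$, and the image of $dK^\circ$ is a bounded spanning
subset.

Fix a determinant form on $W$, and let $\delta<\infty$ be the supremum of its absolute value
on $(dK^\circ)^s$. Choose $x_1,\dots,x_s$ with $|\det(dx_1,\dots,dx_s)|>|a|\delta$. After
scaling by an element of $\fm$ of absolute value close to $1$, we may assume $|x_i|<1$. By
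Cramer's rule, for $y\in K^\circ$ the element $a\,dy\in W$ is a combination of the $dx_i$
with coefficients in $\widehat K^\circ$. Approximating the coefficients in $K^\circ$, we get
\begin{equation}\label{eq:gen}
aM\subset\textstyle\sum_iK^\circ dx_i+pM .
\end{equation}

Add elements $x_{s+1},\dots,x_N$ of absolute value $<1$ so that the $dx_i$ form a basis of
$\Omega^1_K$. Let $u_1,\dots,u_r\in K^\circ$ lift a transcendence basis of $\widetilde K$, and
replace $x_i$ by $x_i+u_i^{p^e}$ for $i\le r$. This achieves (1). It changes $dx_i$ by an
element of $p^eK^\circ du_i$. So \eqref{eq:gen} persists, and for large $e$ the $dx_i$ remain
a basis.

The module $Q=\Omega_{L^\circ/E^\circ}$ is a quotient of $M\otimes_{K^\circ}L^\circ$ in which
the $dx_i$ vanish. It is killed by a power of $p$: if $\alpha\in L^\circ$ is a primitive
element with minimal polynomial $f$, then $p^mL^\circ\subset E^\circ[\alpha]$ for some $m$,
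and $f'(\alpha)d\alpha=0$. By \eqref{eq:gen} we have $aQ\subset(p/a)\cdot aQ$, so $aQ=0$.

Finitely generated submodules of $M\otimes L^\circ$ are free of rank at most $N$. So every
finitely generated submodule of $Q$ has $N$ generators, and its Fitting ideal contains $a^N$.
By (GR3) the different almost contains $a^N$. Write $c=c_1c_2$ with $c_1\in\fm$ and
$|c_2|<|a|^N$. By almost finite projectivity, $c_1z=\sum b_i\lambda_i(z)$ for finitely many
$b_i\in L^\circ$ and linear forms $\lambda_i:L^\circ\to E^\circ$. Finally
$c_2\lambda_i=\Tr(b_i'\,\cdot)$ for some $b_i'\in L^\circ$.
\end{proof}

\section{A cohomology theory of integral forms}

\begin{defn}
Let $Y$ be a separated scheme of finite type over a valued field. Let
$\cA^j_Y\subset\rho^{-1}\Omega^j_Y$ be the subsheaf on $Y^\an$ generated by the local sections
$g\,\dlog f_1\wedge\dots\wedge\dlog f_j$ with $|g|<1$ and $f_i$ invertible. Put
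$\cF^j_Y=\cA^j_Y/\pi\cA^j_Y$. We write $\cF^*$ for the graded algebra $\bigoplus_j\cF^j$,
which has no unit, and $\cF^\bullet$ for the complex with differential $d$. For compact
$T\subset Y^\an$ put
$$\sH(T)=R\Gamma(T,\cF^*)\in D^b(\Lambda).$$
For proper $Y$ we abbreviate $\sH(Y^\an)$ to $\sH(Y)$.
\end{defn}

The stalk $\cA^j_{Y,y}$ is the \emph{full} inverse image of $A^j(\kappa(y))$ in
$\Omega^j_{Y,\rho(y)}$. To see this, let $I$ be the maximal ideal at $\rho(y)$. The kernel of
the map to $\Omega^j_{\kappa(y)}$ is $I\Omega^j+dI\wedge\Omega^{j-1}$. The forms on a local
ring are spanned by products of logarithmic differentials of units, so $I\Omega^j$ lies in
the stalk. So does $dI\wedge\Omega^{j-1}$, since for $z\in I$ we have
$h\,dz=ch(1+z/c)\dlog(1+z/c)$ with $c\in C^\times$ arbitrarily small. Consequently
\begin{equation}\label{eq:stalk}
\cF^j_{Y,y}=F^j(\kappa(y)).
\end{equation}
The sheaves $\cF^j$ are flat over $\Lambda$ and satisfy $\fm\otimes_O\cF^j=\cF^j$. They carry
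three operations.

\medskip\noindent{\bf Pullback.}
Forms can be pulled back along morphisms of schemes and along extensions of the ground
field. By \eqref{eq:stalk}, the restriction of $\cF^*$ to a subscheme, or to a fibre
$(Y'_{\kappa(y)})^\an$, is the sheaf $\cF^*$ of that subscheme or fibre. Replacing the ground
field by its henselization changes neither the space nor the sheaf.

\medskip\noindent{\bf Symbols.}
Let $\cK_i$ be the Zariski sheaf of Milnor $K$-groups. Multiplication by $\dlog$ of symbols
gives pairings $\rho^{-1}\cK_i\otimes\cF^j\to\cF^{i+j}$, which commute with $d$ up to sign.
Thus classes in $H^*(Y,\cK_*)$, with or without supports, act on cohomology. A smooth closed
subvariety $Z$ of codimension $i$ in a smooth $C$-variety $Y$ has a class
$[Z]\in H^i_Z(Y,\cK_i)$, compatible with transversal pullback (Bloch's formula, see
\cite{Ke}).

\medskip\noindent{\bf Traces.}
Let $f:Y'\to Y$ be finite. Let $\cA'\subset\rho^{-1}f_*\Omega^j_{Y'}$ consist of the germs at
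$y$ which lie in $\cA^j_{Y'}$ at all points above $y$. This is a subsheaf, because $f^\an$ is
proper. The map $\cA'/\pi\to f^\an_*\cF^j_{Y'}$ is clearly injective. It is surjective by weak
approximation for the finitely many points above $y$. By Lemma~\ref{lem:trace}, the usual
trace of forms therefore induces
$$\Tr:f^\an_*\cF^j_{Y'}\to\cF^j_Y$$
in each of the following two cases.
\begin{itemize}
\item $f$ is \'etale.
\item $f$ is a surjection of smooth connected $C$-varieties of dimension $j$. Here there is
nothing to check unless $\rho(y)$ is the generic point, as otherwise
$\Omega^j_{\kappa(y)}=0$.
\end{itemize}

\begin{pro}\label{pro:disc}
For every valued field $K$, the natural map
$$F^*(K)\otimes_O\Omega^*_{O[t]/O}\to\sH(\bB^1_K)$$
is an isomorphism. Hence for every compact $T\subset Y^\an$,
\begin{equation}\label{eq:polydisc}
\sH(T)\otimes_O\Omega^*_{O[t_1,\dots,t_d]/O}\xrightarrow{\ \sim\ }\sH(T\times\bB^d).
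\end{equation}
Here $T\times\bB^d$ denotes the part of $(Y\times\bA^d)^\an$ above $T$ where all $|t_i|\le1$.
\end{pro}

\begin{proof}
The second assertion follows from the first by proper base change and induction on $d$. For
the first we may assume $K$ henselian. Put $\bB=\bB^1_K$. A closed point of $\bA^1_K$ then
carries a unique absolute value, and we call the resulting points of $\bB$ \emph{rigid}. At
all other points $\kappa(y)=K(t)$. We compute $H^0(\bB,\cA^j)$ and show that
$H^1(\bB,\cA^j)=0$. This suffices by (B1).

(i) \underline{Global sections}: Put $P=A^j(K)\oplus A^{j-1}(K)\wedge dt$ and
$S=1+\fm K^\circ[t]$. A section of $\cA^j$ is a rational form without poles on $\bB$. So it
equals $\omega/s$ with $\omega\in\Omega^j_{K[t]}=(P\otimes K)[t]$ and $s\in S$. The valuation
ring $V$ of the Gauss point is a localization of $K^\circ[t]$, so the stalk there is
$P\otimes_{K^\circ}V$. The $K^\circ$-module $V/K^\circ[t]$ is torsion free, hence flat.
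Therefore $\omega\in P\otimes V$ forces $\omega\in P[t]$. Thus $H^0(\bB,\cA^j)=S^{-1}P[t]$,
and its reduction modulo $\pi$ is $(P/\pi)[t]$.

(ii) \underline{$H^1(\bB,\cA^0)=0$}: The sheaf $\rho^{-1}\cO$ is resolved by the constant
sheaf $K(t)$ and the direct sum of the principal parts at rigid points. Both terms are
acyclic, so $H^1(\bB,\rho^{-1}\cO)=0$ by partial fractions. A global section of
$\rho^{-1}\cO/\cA^0$ is given by functions $f_i$ as in (B3). It is therefore represented by an
element of $\widehat K\langle t\rangle$, and by density by a polynomial. The claim follows
from the long exact sequence.

(iii) \underline{$H^1(\bB,\cA^j)=0$ for $j\geq 1$}: Let $\cR^j$ be the subsheaf of the
constant sheaf $\Omega^j_{K(t)}$ generated by $\cA^0\cdot\dlog f_1\wedge\dots\wedge\dlog f_j$
for \emph{all} $f_i\in K(t)^\times$. It is a quotient of a direct sum of copies of $\cA^0$.
So $H^1(\bB,\cR^j)=0$ by (ii) and (B1).

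At non-rigid points $\cR^j$ agrees with $\cA^j$. At a rigid point $y$ with minimal
polynomial $f$ we have $\cR^j_y=\cA^j_y+\dlog f\wedge\cA^{j-1}_y$. If a regular form $\beta$
has value zero in $\Omega^{j-1}_{\kappa(y)}$, then $\dlog f\wedge\beta$ is regular with value
zero, and so it lies in $\cA^j_y$. Hence the residues give an exact sequence
$$0\to\cA^j\to\cR^j\to\bigoplus_{y\text{ rigid}}A^{j-1}(\kappa(y))_y\to0 ,$$
whose last term is a sum of skyscraper sheaves. It remains to lift each
$\eta\in A^{j-1}(L)$, where $L=\kappa(y)=K(\alpha)$ and $\alpha$ is the class of $t$, to a
global section of $\cR^j$. As in \cite{BT}, consider
$$\omega=\Tr_{L(t)/K(t)}\bigl(\dlog(t-\alpha)\wedge\eta\bigr).$$
At each point other than $y$ it is regular and lies in $\cA^j$, by Lemma~\ref{lem:trace}.

Let $\tilde\eta\in\cA^{j-1}_y$ lift $\eta$. We must see that $\omega-\dlog f\wedge\tilde\eta$
is regular at $y$ with value in $A^j(L)$. This can be checked over the henselization $B$ of
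the local ring of $\bA^1_K$ at $y$. We have $B\otimes_KL=B\times B'$. On the first factor
$t-\alpha=fw$ for a unit $w$. The second factor is finite \'etale over $B$, and $t-\alpha$ is
a unit in it. So the difference in question is
$$\dlog f\wedge(\eta-\tilde\eta)+\dlog w\wedge\eta
+\Tr_{B'/B}\bigl(\dlog(t-\alpha)\wedge\eta\bigr).$$
All three terms are regular. The first has value zero. The other two have values in
$A^j(L)$, the last by Lemma~\ref{lem:trace}.
\end{proof}

\begin{pro}\label{pro:model}
Let $\cX$ be smooth and projective over $O$. There are isomorphisms
$$\fm\otimes_OR\Gamma(\cX,\Omega^j_{\cX/O}/\pi)\cong R\Gamma(\cX_C^\an,\cF^j),$$
and likewise for the de Rham complexes. They are compatible with multiplication by first
Chern classes of line bundles on $\cX$.
\end{pro}

\begin{proof}
For an affine open $U=\operatorname{Spec}B\subset\cX$, let $T_U\subset U_C^\an$ be the compact
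set on which $|b|\le1$ for all $b\in B$. By the valuative criteria,
$T_{U\cap U'}=T_U\cap T_{U'}$, and a finite affine covering of $\cX$ yields a closed covering
of $\cX_C^\an$. The obvious maps $\fm\otimes\Omega^j_{B/O}/\pi\to R\Gamma(T_U,\cF^j)$ commute
with $d$ and with multiplication by $\dlog$ of units of $B$. Comparing \v Cech complexes, we
are reduced to showing that they are isomorphisms when $B$ is \'etale over
$O[t]=O[t_1,\dots,t_d]$.

Let $f:T_U\to\bB^d_C$ be the induced map. The points above $y$ correspond to the finitely
many points in the closed fibre of the \'etale $\kappa(y)^\circ$-algebra
$B\otimes_{O[t]}\kappa(y)^\circ$, and their valuation rings are the local rings of this
algebra. So \eqref{eq:etale} gives $Rf_*\cF^j=\cF^j\otimes_{O[t]}B$. As $B$ is flat over
$O[t]$, the claim follows from \eqref{eq:polydisc}.
\end{proof}

\section{A K\"unneth formula and the class of the diagonal}

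\begin{pro}\label{pro:kunneth}
Let $Y$ be a projective $C$-variety. For every valued field $K$ finitely generated over
$C$, the product map
$$\gamma_K:F^*(K)\otimes_\Lambda\sH(Y)\to\sH(Y_K)$$
is an isomorphism. Consequently $\sH(X)\otimes^L_\Lambda\sH(Y)\cong\sH(X\times Y)$ for every
projective $C$-variety $X$.
\end{pro}

\begin{proof}
For a scheme $X$ of finite type over a valued field, consider on $X^\an$ the complex
$$\cC=\operatorname{cone}\bigl(\cF^*_X\otimes_\Lambda\sH(Y)\to R\,\mathrm{pr}_*\cF^*_{X\times_CY}\bigr).$$
Its stalk at $x$ is the cone of $\gamma_{\kappa(x)}$. So the second assertion follows from the
first by the projection formula.

Call $K$ \emph{good} if $\gamma_K$ is an isomorphism. The field $C$ is good. Applying
\eqref{eq:polydisc} to both terms of $\cC$, we find
\begin{equation}\label{eq:acyclic}
R\Gamma(\bB^d_K,\cC)=0\quad\text{if $K$ is good.}
\end{equation}

(i) \underline{Gauss points are good}: On $\bB^r_C$, the complex $\cC$ is linear over
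$O[t]=O[t_1,\dots,t_r]$. Let $S\subset O[t]$ be the set of polynomials of Gauss norm $1$. At
any point $x$ other than the Gauss point, some $g\in S$ has $|g(x)|<1$. Such a $g$ acts
nilpotently on the stalks of both terms of $\cC$. So $S^{-1}\cC$ is concentrated at the Gauss
point, where it has the same stalk as $\cC$. That stalk is
$S^{-1}R\Gamma(\bB^r_C,\cC)=0$.

We now use induction on
$$d(K)=\trdeg K/C-\trdeg\widetilde K/\widetilde C\geq0 .$$
Let $d(K)=d$, and assume that all finitely generated valued fields with smaller invariant
are good. Given $0\ne c\in\fm$, choose $x_1,\dots,x_N$ as in Lemma~\ref{lem:proj}. Put
$K_1=C(x_1,\dots,x_r)$ and $K_0=C(x_1,\dots,x_N)$.

(ii) \underline{$K_0$ is good}: The field $K_1$ is good by (i), and $K_0$ is the residue field
of a point of $\bB=\bB^d_{K_1}$. So it is enough to show that $\cC$ vanishes on $\bB$.

Let $\Sigma\subset\bB$ be the set of points $z$ with $\widetilde{\kappa(z)}$ algebraic over
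$\widetilde K_1$. Outside $\Sigma$ we have $d(\kappa(z))<d$, so the stalks of $\cC$ vanish
there. The set $\Sigma$ is totally disconnected. Indeed, two distinct points of a connected
subset of $\bB$ have distinct images under some polynomial map $\bB\to(\bA^1_{K_1})^\an$. By
(B2) the image of the subset contains a point of type 2, and no point of $\Sigma$ maps to such
a point.

Let $\mathcal G$ be a cohomology sheaf of $\cC$. The support of a local section of
$\mathcal G$ is locally compact and totally disconnected, so it has a basis of compact open
subsets. Cutting the section off and extending by zero, we see that every germ of
$\mathcal G$ extends to a global section. So $\mathcal G$ is the filtered union of its
subsheaves generated by finitely many global sections. Each of these is supported on a
compact totally disconnected set, and is therefore acyclic. Hence $\mathcal G$ is acyclic.
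Now \eqref{eq:acyclic} gives $\Gamma(\bB,\mathcal G)=0$, and so $\mathcal G=0$.

(iii) \underline{$K$ is good}: Henselization does not change $\gamma$, so we may work with
$E=K_0^h$ and $L=K^h$. The source and the target of $\gamma_L$ are $L^\circ$-linear. They are
related to those of $\gamma_E$ by pullback and trace maps, which commute with $\gamma$. By
Lemma~\ref{lem:proj}, the identity
$$c\,\omega=\textstyle\sum_ib_i\Tr(b_i'\omega)$$
holds on both, already at the level of sheaves. Since $\gamma_E$ is an isomorphism, $c$ kills
the kernel and the cokernel of $\gamma_L$ on cohomology.

These two modules do not depend on $c$, so they are killed by $\fm$. On the other hand they
are unchanged by $\fm\otimes_O-$, because this functor is exact and fixes the source and the
target. Hence they vanish.
\end{proof}

\begin{pro}\label{pro:finite}
Let $X$ be a smooth projective $C$-variety and $c\in\fm$. Then $c\cdot H^*(X^\an,\cF^*)$ is
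contained in a finitely generated $O$-submodule of $H^*(X^\an,\cF^*)$.
\end{pro}

\begin{proof}
We may assume $X$ connected, of dimension $n$. By Proposition~\ref{pro:model} we have
$R\Gamma((\bP^n)^\an,\cF^n)=(\fm/\pi\fm)[-n]$, with $c[x]$ corresponding to $c$ for every
$C$-point $x$. Choose a finite surjection $f:X\to\bP^n$. Its trace, extended by zero on forms
of degree $<n$, defines
$$\tr:\sH(X)\to(\fm/\pi\fm)[-n].$$
Let $x\in X(C)$ be a point at which $f$ is \'etale. Then $f^\an$ is a local isomorphism of
analytic spaces at $x$, and near $x$ the trace is inverse to the pullback. The class $c[x]$,
with support in $x$, is the pullback of $c[f(x)]$. Hence
\begin{equation}\label{eq:point}
\tr(c[x])=c .
\end{equation}

By Proposition~\ref{pro:kunneth}, $\tr\otimes1$ defines a map
$\tau:\sH(X\times X)\to\sH(X)[-n]$. It is linear over the cohomology of the second factor and
commutes with restriction to points of that factor. Put
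$$\theta=c[\Delta]\in H^n((X\times X)^\an,\cF^n),\qquad w=\tau(\theta)\in H^0(X^\an,\cF^0).$$
By \eqref{eq:point} and (B1), the section $w-c$ vanishes on a dense subset of $X^\an$. By
continuity its local representatives have absolute value at most $|\pi|$. So multiplication
by $w$ on $\cF^*$ is multiplication by $c$.

Let $\alpha\in H^*(X^\an,\cF^*)$. The class $\theta$ comes from a class with support in
$\Delta^\an$, and $p_1^*\alpha-p_2^*\alpha$ restricts to zero on $\Delta^\an$. Their product
therefore vanishes, and
\begin{equation}\label{eq:diag}
c\,\alpha=\tau(\theta\cdot p_2^*\alpha)=\tau(\theta\cdot p_1^*\alpha).
\end{equation}

Now $\sH(X)$ is a filtered colimit of perfect complexes of $\Lambda$-modules. So there are a
perfect complex $P$ and a map $P\to\sH(X)$ such that $\theta$ comes from
$\sH(X)\otimes^L_\Lambda P$. Multiplication by $p_1^*\alpha$ and the map $\tau$ act only on
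the first tensor factor. Thus for every $\alpha$ the right side of \eqref{eq:diag} lies in
the image of $H^*(P)$. This module is finitely generated, since $\Lambda$ is a coherent ring.
\end{proof}

\section{Motivic Hodge and de Rham polynomials}

We use the following presentation \cite[Theorem 3.1, Remark 3.2]{Bit}.

\begin{thm}[Bittner]
The group $K_0(\Var_C)$ is generated by the isomorphism classes of smooth projective
varieties, subject to the relations $[\emptyset]=0$ and
$$[\widetilde X]-[E]=[X]-[Z],$$
where $\widetilde X$ is the blow-up of $X$ along a smooth closed subvariety $Z$, with
exceptional divisor $E$.
\end{thm}

For a smooth projective $C$-variety $X$ put
$$H^{j,q}(X)=H^q(X^\an,\cF^j),\qquad D^i(X)=H^i(X^\an,\cF^\bullet).$$
The first group vanishes unless $0\le j,q\le\dim X$. The second has a finite filtration
whose graded pieces are subquotients of the $H^{j,i-j}(X)$.

\begin{pro}\label{pro:blowup}
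Let $Z\subset X$ be smooth of pure codimension $r\geq 1$. Then
$$H^{j,q}(\widetilde X)\cong H^{j,q}(X)\oplus\bigoplus_{l=1}^{r-1}H^{j-l,q-l}(Z).$$
If $E\to Z$ is the projectivization of a vector bundle of rank $r$, then
$$H^{j,q}(E)\cong\bigoplus_{l=0}^{r-1}H^{j-l,q-l}(Z).$$
The same formulas hold for $D^i$, with the summands $D^{i-2l}(Z)$.
\end{pro}

\begin{proof}
By Propositions~\ref{pro:model} and~\ref{pro:kunneth}, the powers of $c_1(\cO(-1))$ give an
isomorphism
\begin{equation}\label{eq:proj}
\bigoplus_{l=0}^{r-1}F^{j-l}(K)[-l]\xrightarrow{\ \sim\ }R\Gamma((\bP^{r-1}_K)^\an,\cF^j)
\end{equation}
for every finitely generated valued field $K$. The formula for $E$ follows by proper base
change.

Let $b:\widetilde X\to X$ be the blow-up. The class $[E]^l\in H^l_E(\widetilde X,\cK_l)$,
for $l\geq1$, defines a morphism $\bZ_{E^\an}\to\rho^{-1}\cK_l[l]$. Hence it defines a
morphism $\cF_E^{j-l}[-l]\to\cF^j_{\widetilde X}$. Together with the pullbacks from $X$ and
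$Z$, these give a map
$$\cF^j_X\oplus\bigoplus_{l=1}^{r-1}\cF_Z^{j-l}[-l]\to Rb^\an_*\cF^j_{\widetilde X}.$$
It is an isomorphism outside $Z^\an$. At $z\in Z^\an$ its stalk is \eqref{eq:proj} for
$K=\kappa(z)$. This proves the formula for $\widetilde X$.

Symbols act compatibly with $d$ and shift the filtration by degree of forms. So the same
maps are defined for $\cF^\bullet$, and they are isomorphisms because they are so on graded
pieces.
\end{proof}

For an $O$-module $H$, let $\mu(H)\le\infty$ be the least $n$ such that every finitely
generated submodule of $H$ can be generated by $n$ elements. Finitely generated submodules
of $O^n$ are free of rank at most $n$. So $\mu(H)=\dim H/\fm H$ when $H$ is finitely
generated. It follows that $\mu$ is additive on direct sums, and does not increase on
passing to submodules or quotients.

For an exact sequence $0\to H'\to H\to H''\to0$ and $c\in\fm$ we have
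\begin{equation}\label{eq:ext}
\mu(c^2H)\le\mu(cH')+\mu(cH'').
\end{equation}
Indeed, let $N\subset H$ be finitely generated. Then $cN\subset N_1+H'$ for a submodule $N_1$
with at most $\mu(cH'')$ generators, and so $c^2N\subset cN_1+cH'$.

\begin{thm}\label{thm:measure}
For any non-zero $\pi,a\in\fm$ there are unique group homomorphisms
$$\Phi_{\pi,a}:K_0(\Var_C)\to\bZ[u,v],\qquad\Psi_{\pi,a}:K_0(\Var_C)\to\bZ[t]$$
such that, for smooth projective $X$,
$$\Phi_{\pi,a}([X])=\sum_{j,q}\mu\bigl(aH^{j,q}(X)\bigr)u^jv^q,\qquad
\Psi_{\pi,a}([X])=\sum_i\mu\bigl(aD^i(X)\bigr)t^i .$$
They satisfy {\rm(ii)} and {\rm(iii)} of Theorem~\ref{thm:A}, and they vanish on the kernel of
$K_0(\Var_C)\to\widehat\cM_C$.
\end{thm}

\begin{proof}
The numbers $\mu(aH^{j,q}(X))$ are finite for all $a\in\fm$ by Proposition~\ref{pro:finite}.
So are the numbers $\mu(aD^i(X))$, by \eqref{eq:ext} and because every element of $\fm$ is a
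square. Proposition~\ref{pro:blowup}, applied to each component of the centre, gives
$$H^{j,q}(\widetilde X)\oplus H^{j,q}(Z)\cong H^{j,q}(X)\oplus H^{j,q}(E),$$
and likewise for $D^i$. So Bittner's relations hold.

Property (ii) is the formula for the projective bundle $X\times\bP^1\to X$. By resolution of
singularities over $C$, the class of a variety $Y$ is a combination of classes of smooth
projective varieties of dimension at most $\dim Y$. This gives (iii).

By (ii), both maps extend to $K_0(\Var_C)[\bL^{-1}]$, with values in Laurent polynomials. By
(iii), the image of $[Y]\bL^{-i}$ has degree at most $2(\dim Y-i)$. So the image of a class
which dies in $\widehat\cM_C$ has degree at most $-2m$ for every $m$, and is zero.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $\varpi$ be a uniformizer of $R$. For $1\le e\le m$ take
$$\pi=\varpi^m,\qquad|\varpi|^e<|a|<|\varpi|^{e-1}.$$
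Let $\cX$ be smooth and projective over $R$. By Proposition~\ref{pro:model} and flat base
change,
$$H^{j,q}(\cX_C)\cong\fm\otimes_RH^q(\cX,\Omega^j_{\cX/R}/\varpi^m).$$
A cyclic summand $R/\varpi^l$ contributes $\fm/\varpi^l\fm$. The number
$\mu(a\cdot\fm/\varpi^l\fm)$ equals $1$ if $l\ge e$, and $0$ otherwise. So the coefficient of
$u^jv^q$ in $\Phi_{\pi,a}([\cX_C])$ is the number of cyclic summands of length at least $e$ in
$H^q(\cX,\Omega^j_{\cX/R}/\varpi^m)$. The same holds for $\Psi_{\pi,a}$ and de Rham
cohomology. The choice $m=e=1$ proves Theorem~\ref{thm:A}.

Now let $e$ and $m$ vary. By Theorem~\ref{thm:measure}, the class of $\cX_C$ in
$\widehat\cM_C$ determines every module $H^q(\cX,\Omega^j_{\cX/R}/\varpi^m)$ up to
isomorphism. Write $H^q(\cX,\Omega^j_{\cX/R})=R^{b_q}\oplus T_q$ with $T_q$ torsion. A perfect
complex over $R$ is the direct sum of its shifted cohomology modules. So if $\varpi^{m-1}$
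kills all $T_q$, then
$$H^q(\cX,\Omega^j_{\cX/R}/\varpi^m)\cong(R/\varpi^m)^{b_q}\oplus T_q\oplus T_{q+1}.$$
This determines $b_q$, and it determines $T_q$ by descending induction on $q$. The argument
for de Rham cohomology is the same. The case $m=1$ gives the assertion on special fibres.
For $R=W(k)$, the de Rham cohomology of $\cX$ is the crystalline cohomology of $\cX_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(i) Nefness passes from the special fibre to the generic fibre. So the geometric generic
fibres are birational varieties with nef canonical class. They are $K$-equivalent, and
Theorem~\ref{thm:B} applies.

(ii) We may assume $R$ complete. Let $\cX$ be the lifting of $X$, with ample line bundle $L$,
and let $U$ be the common open subset. Let $\mathfrak U$ be the corresponding open subscheme
of the $\varpi$-adic completion of $\cX$. For a vector bundle $\mathcal E$ on $X'$, the
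codimension hypothesis implies that $H^i(X',\mathcal E)\to H^i(U,\mathcal E)$ is bijective for
$i\le1$ and injective for $i=2$.

Take $\mathcal E=T_{X'}$. At each order the obstruction to lifting $X'$ vanishes, since it
vanishes on $U$, and the lifting can be adjusted to agree with $\mathfrak U$. So $\mathfrak U$
extends to a smooth formal lifting $\mathfrak X'$ of $X'$. Taking $\mathcal E=\cO_{X'}$, we
see in the same way that every line bundle on $\mathfrak U$ extends to $\mathfrak X'$.

Restrict an ample line bundle from $X'$ to $U$, and extend it to $X$. Since
$H^2(X,\cO_X)=0$, it lifts to a line bundle $L'$ on $\cX$. Both $L$ and $L'$ extend from
$\mathfrak U$ to $\mathfrak X'$, where $L'$ is ample. By Grothendieck's existence theorem,
$\mathfrak X'$ and the two line bundles come from a smooth projective $R$-scheme $\cX'$.

By the theorem on formal functions and extension of sections in codimension two,
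$$H^0(\cX,L^i\otimes L'^{\,l})=H^0(\mathfrak U,L^i\otimes L'^{\,l})
=H^0(\cX',L^i\otimes L'^{\,l})$$
for all $i,l\ge0$, compatibly with products. The quotients of sections of equal bidegree form
the function field of $\cX$, because $L$ is ample on $\cX$. They also form the function field
of $\cX'$, because $L'$ is ample on $\cX'$. So $\cX$ and $\cX'$ are birational over $R$, and
(i) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} T.~Annala, M.~Satriano and E.~Sundbo, \emph{Grothendieck ring of varieties and
at-the-characteristic numerical invariants}, arXiv:2610.02690.

\bibitem{Bar} W.~Bartenwerfer, \emph{Die h\"oheren metrischen Kohomologiegruppen affinoider
R\"aume}, Indag. Math. 44 (1982).

\bibitem{BT} H.~Bass and J.~Tate, \emph{The Milnor ring of a global field}, in: Algebraic
$K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{Bat} V.~Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers},
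in: New Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.

\bibitem{Ber} V.~Berkovich, \emph{Spectral Theory and Analytic Geometry over Non-Archimedean
Fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory},
Publ. Math. IH\'ES 128 (2018).

\bibitem{Bit} F.~Bittner, \emph{The universal Euler characteristic for varieties of
characteristic zero}, Compos. Math. 140 (2004), 1011--1032.

\bibitem{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in
char.~$p$, III}, Invent. Math. 35 (1976).

\bibitem{Del} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in:
SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{DL} J.~Denef and F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and
motivic integration}, Invent. Math. 135 (1999).

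\bibitem{GR} O.~Gabber and L.~Ramero, \emph{Almost Ring Theory}, Lecture Notes in Math. 1800,
Springer, 2003.

\bibitem{Gros} M.~Gros, \emph{Classes de Chern et classes de cycles en cohomologie de
Hodge--Witt logarithmique}, M\'em. Soc. Math. France 21 (1985).

\bibitem{HKK} A.~Huber, S.~Kebekus and S.~Kelly, \emph{Differential forms in positive
characteristic avoiding resolution of singularities}, Bull. Soc. Math. France 145 (2017).

\bibitem{Ke} M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175
(2009).

\bibitem{Ko} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. 113 (1989).

\bibitem{Lie} C.~Liedtke, \emph{Arithmetic moduli and lifting of Enriques surfaces},
J. Reine Angew. Math. 706 (2015).

\bibitem{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982).

\bibitem{Te} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic
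spaces}, in: Nonarchimedean and Tropical Geometry, Simons Symposia, Springer, 2016.

\end{thebibliography}

\end{document}
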